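\documentclass[12pt, a4paper, reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}

\title[Purity for torsors in dimension three]{Three-dimensional case of the Colliot-Th{\'e}l{\`e}ne--Sansuc purity conjecture for torsors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\AffSp}{\mathbb{A}}
\newcommand{\ProjSp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\simc}{\mathrm{sc}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\newtheorem{theorem}{Theorem}[section]
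\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\begin{abstract}
The purity conjecture of Colliot-Th{\'e}l{\`e}ne and Sansuc predicts that a torsor under a reductive group over the fraction field of a regular semilocal domain extends to the ring as soon as it extends in codimension one. We prove it in dimension three, for all reductive group schemes and all regular rings, including ramified rings of mixed characteristic. We also obtain the Nisnevich conjecture for three-dimensional regular local rings that are unramified or henselian, with no condition on the regular parameter.
\end{abstract}

\maketitle

\section{Introduction}

Colliot-Th{\'e}l{\`e}ne and Sansuc \cite[\S 6]{CTS79} asked whether torsors under reductive groups satisfy purity, and they proved that this is so in dimension at most two. In Theorem \ref{purity} we settle the next case, that of regular semilocal rings of dimension three. The conjecture below is the local form of their question; see \cite{AW15, Ces22}.

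\begin{conjecture}[Colliot-Th{\'e}l{\`e}ne--Sansuc]\label{cts}
Let $R$ be a regular semilocal domain with fraction field $K$, and let $G$ be a reductive $R$-group scheme. Every unramified $G$-torsor over $K$ (i.e., one that extends to $R_\fp$ for each prime $\fp$ of height one) extends to a $G$-torsor over $R$.
\end{conjecture}

\begin{theorem}\label{purity}
Conjecture \ref{cts} holds whenever $\dim R\leqslant 3$.
\end{theorem}

There is no assumption on $G$, on the residue fields, or on the ramification or excellence of $R$. We record two consequences.

\begin{corollary}
Let $R$ be a regular semilocal domain of dimension at most three with fraction field $K$. A reductive $K$-group that has a reductive model over $R_\fp$ for each prime $\fp$ of height one has a reductive model over $R$.
\end{corollary}
\begin{proof}
We follow \cite{Ces22}. The Galois action on the based root datum is unramified in codimension one. By Zariski--Nagata purity it defines a quasi-split reductive $R$-group $G_0$. The given group is the twist of $G_{0,K}$ by a $G_0^{\mathrm{ad}}$-torsor, and its models show that this torsor is unramified. Extend the torsor by Theorem \ref{purity} and twist $G_0$.
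\end{proof}

\begin{corollary}
Let $R$ and $K$ be as above. An octonion or Albert algebra over $K$ that extends to $R_\fp$ for each prime $\fp$ of height one extends to $R$.
\end{corollary}
\begin{proof}
These algebras are classified by torsors under the split groups of types $G_2$ and $F_4$, over any ring \cite{GPR24}.
\end{proof}

Above dimension two, Conjecture \ref{cts} had been established only for particular groups. Tori are treated in \cite{CTS79}, various classical groups in characteristic zero in \cite{Pan10}, and certain groups of types $G_2$ and $F_4$ in \cite{CP07, CP13}. For quadratic forms see \cite{PP10}, and \cite{PGT26} for unramified rings of mixed characteristic. The case of $\PGL_n$ is tied to purity for the Brauer group, which in dimension three is due to Gabber \cite{Gab81}; see \cite{AW15}, where purity is also shown to fail for non-local rings.

Our construction applies to a second conjecture as well. A reductive group over a local ring is called \emph{totally isotropic} if it has a \emph{strictly proper} parabolic subgroup, that is, one that contains no simple factor of any geometric fiber.

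\begin{conjecture}[Nisnevich]\label{nis}
Let $(R,\fm)$ be a regular local ring, let $r\in\fm-\fm^2$, and let $G$ be a reductive $R$-group scheme such that $G_{R/rR}$ is totally isotropic. Every generically trivial $G$-torsor over $R[1/r]$ is trivial.
\end{conjecture}

\begin{theorem}\label{nis-three}
Let $R$, $r$ and $G$ be as in Conjecture \ref{nis}, with $\dim R\leqslant 3$. Assume that the Grothendieck--Serre conjecture holds for $G$, i.e., that generically trivial $G$-torsors over $R$ are trivial. Then every generically trivial $G$-torsor over $R[1/r]$ is trivial.
\end{theorem}

\begin{corollary}\label{nis-cases}
Conjecture \ref{nis} holds if $\dim R\leqslant 3$ and one of the following conditions is satisfied: $R$ is unramified; $R$ is henselian; $2\in R^\times$ and $G=\SO(q)$ for a nondegenerate quadratic form $q$.
\end{corollary}
\begin{proof}
In these three cases the Grothendieck--Serre conjecture is known by \cite{Liu26}, by \cite{Guo22} together with \cite[6.6.1]{CTS79}, and by \cite[Corollary 6.4]{Tur26}, respectively.
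\end{proof}

Nisnevich \cite{Nis89} proved his conjecture for quasi-split groups over two-dimensional rings with infinite residue field. Fedorov \cite{Fed21} showed that an isotropy assumption is necessary. Rings containing a field are covered by \cite{Fed21, Ces24}, and variants for smooth schemes over Pr{\"u}fer bases appear in \cite{GL23}. For $G=\GL_n$ the conjecture is a question of Quillen. Gabber \cite{Gab81} answered it in dimension three (see also \cite{Swa88}), and Li \cite{Li26} recently did so in dimension four. Theorem \ref{nis-three} extends Gabber's theorem to reductive groups. Note that in Corollary \ref{nis-cases} the quotient $R/rR$ may be ramified even if $R$ is not.

\begin{remark}
We do not prove either conjecture in dimension four or higher. For a ramified non-henselian ring and a general group, Theorem \ref{nis-three} is only a reduction to the Grothendieck--Serre conjecture. Theorem \ref{purity} is unconditional.
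\end{remark}

The proof of Theorem \ref{purity} has two steps. In Lemma \ref{extension-to-tower} we extend the torsor to a scheme obtained from $\spec R$ by repeatedly blowing up regular curves. We then contract the exceptional divisors one at a time. Before each contraction, geometric Lemma \ref{geom-lemma} allows us to modify the torsor so that it becomes constant on the exceptional line. Here we use the classification of torsors on the projective line.

\begin{theorem}[{\cite{Ans18}}]\label{line}
Let $G$ be a reductive group over a field $k$. For every $G$-torsor $E$ over $\ProjSp^1_k$ there are a $G$-torsor $E_0$ over $k$ and a cocharacter $\lambda\colon\Gm\to\Aut(E_0)$ such that $E$ is the twist of the constant torsor $E_0$ by $\lambda_*\cO(1)$.
\end{theorem}

The idea of correcting a torsor on a closed fiber, by modifying it along a divisor over which the group is isotropic, is due to Fedorov and Panin \cite{FP15}; see also \cite{CF23}. They work on the projective line over $R$, whereas we work on a blow-up of $\spec R$ itself.

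\medskip

The following notation is used in all sections. Let $R$ be a regular semilocal domain of dimension at most three, $K$ its fraction field, $X=\spec R$, and $G$ a reductive $R$-group scheme. Reductive groups have connected fibers. We fix a closed embedding $G\subset\GL_n$ \cite[Corollary 3.2]{Tho87}. The quotient $\GL_n/G$ is affine \cite[Theorems 9.4.1 and 9.7.5]{Alp14}. For a $G$-torsor $E$, we write $\cV(E)$ for the associated vector bundle and $\Aut(E)$ for its automorphism group scheme. For a reductive group $H$, we write $H^\simc$ for the simply connected cover of its derived group. A closed fiber is a fiber over a closed point of $X$. A torsor over $\ProjSp^1_k$ is \emph{constant} if it is pulled back from $k$.

\section{Reduction to a torsor on a tower of blow-ups}

The first two lemmas go back to \cite[\S 6]{CTS79}.

\begin{lemma}\label{structure-descent}
Let $\pi\colon Y'\to Y$ be a morphism of noetherian $R$-schemes with $\pi_*\cO_{Y'}=\cO_Y$, and let $E$ be a $G$-torsor over $Y'$. If $\cV(E)$ is the pullback of a vector bundle $\cV$ on $Y$, then $E$ is the pullback of a $G$-torsor over $Y$.
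\end{lemma}
\begin{proof}
Reductions of $\cV$ to $G$ are sections of $\operatorname{Isom}(\cO^n,\cV)/G$. This scheme is affine over $Y$, so its points with values in $Y'$ and in $Y$ are the same.
\end{proof}

\begin{lemma}\label{codim-two}
Let $E$ be a $G$-torsor over a dense open subset of $X$ whose generic fiber is unramified. Then $E$ extends to the complement of finitely many maximal ideals of height three.
\end{lemma}
\begin{proof}
Let $U$ be the domain of $E$, and let $\fp\notin U$ be a prime of height one. A model over $R_\fp$ spreads out to a neighborhood $U'$ of $\fp$. Since $U\cap\spec R_\fp=\spec K$, after shrinking $U'$ the generic isomorphism between the two torsors is defined on $U\cap U'$, and we can glue. After finitely many steps, $X-U$ has codimension at least two. The reflexive extension of $\cV(E)$ to $X$ is free at all primes of height at most two. It remains to apply Lemma \ref{structure-descent}.
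\end{proof}

From now on, $U\subset X$ denotes the complement of finitely many maximal ideals of height three.

\begin{construction}\label{tower}
For each $\fm\notin U$, choose $x_\fm,a_\fm,b_\fm\in R$ that form a regular system of parameters of $R_\fm$, with $a_\fm$ invertible at the other maximal ideals. Then $\Gamma_\fm=\{a_\fm=b_\fm=0\}$ is the spectrum of a dvr with uniformizer $x_\fm$.

Let $Y$ be a projective $X$-scheme, and let $y\in Y$ be a closed point over some $\fm\notin U$. A \emph{branch} at $y$ is a closed subscheme $\Gamma\subset Y$ that lies over $\Gamma_\fm$ and is the spectrum of a dvr with closed point $y$ and uniformizer $x_\fm$. The generic point of a branch lies over $U$. Branches at distinct points are disjoint. A \emph{tower} is a sequence
\[
Y_m\to\dots\to Y_1\to Y_0=X
\]
in which each $Y_{i+1}$ is the blow-up of $Y_i$ along a branch. We claim that in any tower
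\begin{enumerate}
\item $Y_i$ is regular, integral and projective over $X$, its closed fibers have dimension at most one, and $Y_i\to X$ is an isomorphism away from the curves $\Gamma_\fm$;
\item every closed point of $Y_i$ over $X-U$ has a three-dimensional local ring and admits a branch.
\end{enumerate}
This is clear for $i=0$. Assume it for $Y_i$, and let $\Gamma=\spec V$ be the branch that is blown up. It is regular of codimension two. Hence $Y_{i+1}$ is regular, and the exceptional divisor is $\ProjSp^1_V$. This gives (1) and the assertion on dimensions in (2).

Branches at the other points of $Y_i$ lift to $Y_{i+1}$. A closed point of $\ProjSp^1_V$ is given, in one of the two standard charts, by a monic irreducible polynomial over the residue field of $V$. If $P\in V[t]$ is a monic lift, then $V[t]/(P)$ is a dvr with uniformizer $x_\fm$, and it is finite over $V$. Its spectrum is the required branch.
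\end{construction}

We will see that any torsor over $U$ extends to a suitable tower. The reason is a theorem of Abhyankar \cite[Lemma 12]{Abh56}: the union of an infinite sequence of two-dimensional regular local rings, each a local quadratic transform of the previous one, is a valuation ring. It is combined with the next lemma, which is close to results on curves over valuation rings in \cite{GL24}.

\begin{lemma}\label{free-kernel}
Let $O$ be a local domain, and let $x\in O$ be a nonzero element such that $O/xO$ is a valuation ring. Let $\varphi\colon O^c\to O^d$ be a linear map whose cokernel is killed by a power of $x$. Then $\ker\varphi$ is free of finite rank.
\end{lemma}
\begin{proof}
Put $\bar O=O/xO$. Each nonzero finitely generated submodule of $\bar O$ is isomorphic to $\bar O$, so $\bar O$ is a coherent $O$-module. Coherent modules are closed under extensions, kernels and cokernels. Hence the modules $O/x^jO$, the module $N=\operatorname{coker}\varphi$, and the quotients $x^jN/x^{j+1}N$ are coherent.

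These quotients are therefore finitely presented over the valuation ring $\bar O$, and they have finite free resolutions of length at most one over $\bar O$. So they have resolutions of length at most two by finite free $O$-modules, and the same is true of $N$. By Schanuel's lemma, $\ker\varphi$ is finitely generated and projective. It is free because $O$ is local.
\end{proof}

\begin{lemma}\label{extension-to-tower}
For every $G$-torsor $E$ over $U$, there is a tower such that the pullback of $E$ to $Y_m\times_XU$ extends to a $G$-torsor over $Y_m$.
\end{lemma}
\begin{proof}
For any tower, the complement of $Y_i\times_XU$ in $Y_i$ has codimension at least two. So the pullback of $\cV(E)$ has a unique reflexive extension to $Y_i$. This extension is locally free outside finitely many closed points, which we call bad. Blow up a branch at each bad point, and repeat. Every new bad point lies over an old one. By Lemma \ref{structure-descent}, it suffices to show that the process stops.

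If it does not, K{\"o}nig's lemma gives an infinite chain of bad points, each lying over the previous one. Let $O_0\subset O_1\subset\cdots$ be their local rings, with $O_0=R_\fm$. Let $M_i$ be the corresponding nonfree reflexive $O_i$-modules, and put $x=x_\fm$. The ring $O_{i+1}$ is a local ring of the blow-up of $O_i$ along an ideal $(a,b)$, where $x,a,b$ is a regular system of parameters. Hence $O_{i+1}/(x)$ is a two-dimensional quadratic transform of $O_i/(x)$. Put $O=\bigcup O_i$. By Abhyankar's theorem, $O/xO$ is a valuation ring. Moreover, $xO\cap O_i=xO_i$ for all $i$.

The dual $M_0^\vee$ has depth at least two, so it has projective dimension at most one. Dualizing a free resolution, we get $M_0=\ker\varphi$ for a map $\varphi\colon O_0^c\to O_0^d$ whose cokernel $\operatorname{Ext}^1(M_0^\vee,O_0)$ has finite length. The module $\ker(\varphi\otimes O_i)$ is reflexive, and it agrees with $M_i$ over $U$, where $\varphi$ is surjective. Thus $M_i=\ker(\varphi\otimes O_i)$, and $M=\bigcup M_i$ is the kernel of $\varphi\otimes O$. By Lemma \ref{free-kernel}, $M$ has a basis $e_1,\dots,e_n$.

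Choose $i$ so large that $M_i$ contains all $e_\nu$ and the submodule $M'=\bigoplus O_ie_\nu$ contains a finite set of generators of $M_0$. Since $\varphi$ is surjective after inverting $x$, the module $M_i[1/x]$ is generated by $M_0$. So $M_i/M'$ is killed by a power of $x$. On the other hand, suppose that $w\in M_i$ and $xw=\sum c_\nu e_\nu$ with $c_\nu\in O_i$. Then $c_\nu\in xO\cap O_i=xO_i$, and hence $w\in M'$. Therefore $M_i=M'$ is free, a contradiction.
\end{proof}

\section{Auxiliary results}

\begin{definition}
Let $k$ be a field that is an $R$-algebra. A $G$-torsor over $\ProjSp^1_k$ is \emph{topologically trivial} if, over an algebraic closure of $k$, it lifts to a $G^\simc$-torsor.
\end{definition}

\begin{lemma}\label{top-trivial}
\leavevmode
\begin{enumerate}
\item Let $V$ be a dvr that is an $R$-algebra, and let $E$ be a $G$-torsor over $\ProjSp^1_V$. If $E$ is topologically trivial over the fraction field of $V$, then it is so over the residue field.
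\item A topologically trivial $G$-torsor over $\ProjSp^1_k$ is the twist of a constant torsor $E_0$ by an $\Aut(E_0)^\simc$-torsor that is trivial over every affine open subset of $\ProjSp^1_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that the base $A$ is a strictly henselian dvr or an algebraically closed field. Then $G_A$ has a split maximal torus $T$. Let $T^\simc$ be its preimage in $G^\simc$. The group $\widetilde G=G^\simc\rtimes T$ surjects onto $G$, with central kernel isomorphic to $T^\simc$. Since $H^2(\ProjSp^1_A,\Gm)=0$, every $G$-torsor over $\ProjSp^1_A$ lifts to $\widetilde G$. The induced $T$-torsor has a degree $\delta\in X_*(T)$. A change of the lift adds to $\delta$ an arbitrary element of $X_*(T^\simc)$, and $\delta=0$ if and only if the lift reduces to $G^\simc$. Hence a geometric fiber is topologically trivial if and only if $\delta\in X_*(T^\simc)$. Applied to the strict henselization of $V$, this proves (1).

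For (2), take $E_0$ and $\lambda$ as in Theorem \ref{line}, and put $H=\Aut(E_0)$. Over $\bar k$ we can identify $H$ with $G$ in such a way that $\lambda\in X_*(T)$, and we can take $\delta=\lambda$. So $\lambda$ lifts to $H^\simc$. The lift is unique, and therefore it is defined over $k$.

By \cite[Th{\'e}or{\`e}me 7.2]{BT65} and \cite[Corollaire 4.6]{BT72}, a maximal split torus of $H^\simc$ lies in a split simply connected semisimple subgroup $H'$. So the torsor $\lambda_*\cO(1)$ comes from a generically trivial $H'$-torsor. Generically trivial torsors under a split simply connected group over a Dedekind domain are trivial \cite[Satz 3.3]{Har67}.
\end{proof}

\begin{definition}\label{elementary}
Let $Y$ be an $R$-scheme, and let $D\subset Y$ be an effective Cartier divisor. A \emph{neighborhood} of $D$ is an affine scheme $W$, {\'e}tale over $Y$, such that $W\times_YD\to D$ is an isomorphism and $W\times_YD$ is cut out in $W$ by one function $f$. We identify $D$ with $W\times_YD$.

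Let $E$ be a $G$-torsor over $Y$. Suppose that a splitting of $\Aut(E)^\simc$ over $W$ is given, and let $g\in\Aut(E)^\simc(W_f)$ be a product of root elements. By Nisnevich descent, we can glue $E|_{Y-D}$ and $E|_W$ along $g$. The resulting torsor $E'$ is called an \emph{elementary modification} of $E$.
\end{definition}

\begin{remark}\label{elementary-properties}
The torsors $E$ and $E'$ are isomorphic over $Y-D$ and over $W$. Using $g^{-1}$, we see that $E$ is also an elementary modification of $E'$. Moreover, $E'$ is the twist of $E$ by an $\Aut(E)^\simc$-torsor. If a pullback of $E$ lifts to a $G^\simc$-torsor $\widetilde E$, then the pullback of $\Aut(E)^\simc$ is $\Aut(\widetilde E)$. So the corresponding pullback of $E'$ lifts to $G^\simc$ as well.
\end{remark}

\begin{lemma}\label{contraction}
Let $\pi\colon Y_{i+1}\to Y_i$ be a step of a tower, namely the blow-up of a branch at $y$, and put $C=\pi^{-1}(y)\cong\ProjSp^1_{k(y)}$. A $G$-torsor $E$ over $Y_{i+1}$ that is constant on $C$ is the pullback of a $G$-torsor over $Y_i$.
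\end{lemma}
\begin{proof}
The bundle $\cV=\cV(E)$ is trivial on $C$. The ideal $\mathcal I$ of $C$ is generated by the maximal ideal of $y$. So each $\mathcal I^j\cV/\mathcal I^{j+1}\cV$ is a quotient of a trivial bundle on $C$, and it has no $H^1$. By the theorem on formal functions, a basis of $\cV|_C$ lifts to sections of $\cV$ over the preimage of an open set containing $y$. Since $\pi$ is proper, after shrinking this set the sections form a basis.

This open set contains the whole branch, and $\pi$ is an isomorphism away from the branch. Hence $\cV$ is the pullback of the vector bundle $\pi_*\cV$, and Lemma \ref{structure-descent} applies.
\end{proof}

\section{Geometric lemma}

The next lemma produces a divisor along which a given group splits. The use of torsion in the Picard group over finite fields is a standard device; compare \cite{GLL15}.

\begin{lemma}\label{geom-lemma}
Let $Y$ be a regular integral projective $X$-scheme whose closed fibers have dimension at most one. Let $C$ be an irreducible curve in a closed fiber, and let $\cH$ be a semisimple $Y$-group scheme. Then there exist an effective Cartier divisor $D\subset Y$ and a neighborhood $W$ of $D$ such that
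\begin{enumerate}
\item $D$ is finite over $X$;
\item $D\cap C\neq\varnothing$;
\item $\cH_W$ is split.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be the union of the closed fibers of $Y$. Over the semilocalization of $Y$ at the generic points of $F$, the group $\cH$ is split by a finite {\'e}tale cover \cite[XXIV, 4.1.5]{SGA3}. Spread this cover out over an open set $Y^\circ$ containing these points, and let $\rho\colon Y'\to Y$ be the normalization of $Y$ in it. Then $\rho$ is finite, it is {\'e}tale over $Y^\circ$, and $\cH$ is split over $\rho^{-1}(Y^\circ)$. Put $F'=\rho^{-1}(F)$. The set $\Sigma=F'-\rho^{-1}(Y^\circ)$ is finite. Fix an ample line bundle $L$ on $Y'$.

We first work in the fiber $F'_k$ of $Y'$ over one closed point of $X$, with residue field $k$. We claim that some positive power of $L$ has a section over $F'_k$ whose zero set
\renewcommand{\theenumi}{\roman{enumi}}%
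\begin{enumerate}
\item is finite and disjoint from $\Sigma$,
\item maps injectively to $F$ on geometric points.
\end{enumerate}
\renewcommand{\theenumi}{\arabic{enumi}}%

Suppose that $k$ is infinite, and take a very ample power of $L$. Over $\bar k$, the pairs of distinct points of $F'_k$ with the same image in $F$ form a family of dimension at most one. Vanishing at both points of a pair is a condition of codimension two on sections. So the sections violating (ii) lie in a proper closed subset. Those violating (i) lie in finitely many proper linear subspaces. As $k$ is infinite, a section defined over $k$ avoids both.

Suppose that $k$ has $q$ elements. Let $F'_j$ be the one-dimensional irreducible components of $F'_k$, and let $N$ be large and sufficiently divisible. By Weil's estimate, $F'_j$ has at least $cq^N/N$ closed points of degree $N$, for a constant $c>0$. Only $O(q^{N/2})$ of them have an image of smaller degree in $F$. So we can choose closed points $p_j\in F'_j-\Sigma$ with pairwise distinct images and with $k(p_j)=k(\rho(p_j))$. We can also arrange that $p_j$ lies on no other component and is not an embedded point. Then there is an effective Cartier divisor $P_j$ on $F'_k$ supported at $p_j$.

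For suitable positive integers $e$ and $e_j$, the line bundle $L^e(-\sum e_jP_j)$ has degree zero on all components. Numerically trivial line bundles on a projective scheme over a finite field form a finite group. Hence some power of $L$ has a section whose zero set consists of the points $p_j$. This proves the claim.

Conditions (i) and (ii) are preserved when a section is raised to a power. So we may use the same power $L^e$ for all closed fibers, with $e$ as large as we wish. By Serre vanishing, the chosen sections lift to a section $s\in H^0(Y',L^e)$. Put $D'=\{s=0\}$. This scheme is projective over $X$ with finite closed fibers, so it is finite over $X$. By (i), its closed points lie over $Y^\circ$, and hence so does all of $D'$.

The morphism $D'\to Y$ is thus finite and unramified. By (ii), its fiber over a closed point $y$ is empty or equal to $\spec k(y)$. By Nakayama's lemma, it is a closed immersion. Let $D$ be its image, which satisfies (1). Since $L$ is ample, $D'$ meets every curve in $F'$, and this gives (2).

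Finally, $D'$ is a section of the finite {\'e}tale cover $\rho^{-1}(D)\to D$, so it is open and closed in $\rho^{-1}(D)$. Since $D'$ has finitely many closed points, it lies in an affine open set $W\subset\rho^{-1}(Y^\circ)$ that misses the rest of $\rho^{-1}(D)$ and over which $L$ is trivial. Then $W\times_YD=D'$ is cut out by the function $f$ corresponding to $s$. Every component of the normal scheme $Y'$ surjects onto $Y$, so it contains a curve over $C$ and is not contained in $D'$. Hence $f$ is not a zero divisor. Therefore $D$ is an effective Cartier divisor, and $W$ is a neighborhood of $D$ satisfying (3).
\end{proof}

\begin{corollary}\label{straightening}
Let $Y$ be as in Lemma \ref{geom-lemma}, and let $C\cong\ProjSp^1_k$ be a closed subscheme of a closed fiber. Let $E$ be a $G$-torsor over $Y$ that is topologically trivial on $C$. Then some elementary modification of $E$ is constant on $C$.
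\end{corollary}
\begin{proof}
Apply Lemma \ref{geom-lemma} to $\cH=\Aut(E)^\simc$, and fix a splitting of $\cH_W$. The scheme $W_C=W\times_YC$ is a smooth curve over $k$, closed in $W$. Since $D$ has finitely many closed points, we are free to shrink $W$ so as to omit finitely many closed points of $W_C-D$.

By Lemma \ref{top-trivial}(2), $E|_C$ is the twist of a constant torsor $E_0$ by a torsor $Q$ under $\Aut(E_0)^\simc$. The set $D\cap C$ is finite and nonempty. So $Q$ is trivial over $C-D$, and also over an open subset of $C$ containing $D\cap C$. After shrinking $W$, it is trivial over $W_C$. These trivializations identify $E$ with $E_0$, and $\cH$ with $\Aut(E_0)^\simc$, over $C-D$ and over $W_C$. Consequently, $E_0$ is obtained by gluing $E|_{C-D}$ and $E|_{W_C}$ along an element $\bar g\in\cH(W_{C,f})$.

The points of a split simply connected group over a field are generated by root elements \cite{Ste68}. We apply this to the function fields of the components of $W_C$. After shrinking $W$ again, $\bar g$ is a product of root elements with coefficients in $\cO(W_{C,f})$. The map $\cO(W_f)\to\cO(W_{C,f})$ is surjective, so we can lift the coefficients. We obtain a product of root elements $g\in\cH(W_f)$ lifting $\bar g$. The elementary modification defined by $g$ restricts to $E_0$ on $C$.
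\end{proof}

\section{Proof of Theorem \ref{purity}}

The following lemma will also be used for Theorem \ref{nis-three}.

\begin{lemma}\label{chain}
Let $E$ be a $G$-torsor over $U$. There exist a tower $Y_m\to\dots\to Y_0=X$ and $G$-torsors $E_i$ over $Y_i$ with the following properties:
\begin{enumerate}
\item $E_m$ agrees with the pullback of $E$ over $Y_m\times_XU$;
\item for $0\leqslant i<m$, the pullback of $E_i$ to $Y_{i+1}$ is an elementary modification of $E_{i+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma \ref{extension-to-tower} provides the tower and $E_m$. We construct the remaining torsors by descending induction, preserving the following condition.
\begin{itemize}
\item[$(*)$] For every algebraically closed field $\Omega$ and every morphism $\ProjSp^1_\Omega\to Y_i$ lying over an $\Omega$-point of $U$, the pullback of $E_i$ is topologically trivial.
\end{itemize}
For $i=m$, these pullbacks are trivial by (1).

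Suppose that $E_{i+1}$ has been constructed. Let $\Gamma=\spec V\subset Y_i$ be the center of the blow-up, and let $C$ be the special fiber of the exceptional divisor $\ProjSp^1_V$. The generic point of $\Gamma$ lies over $U$. So by $(*)$, the torsor $E_{i+1}$ is topologically trivial on the generic fiber of $\ProjSp^1_V$. By Lemma \ref{top-trivial}(1), it is topologically trivial on $C$. Corollary \ref{straightening} gives an elementary modification $E'_{i+1}$ that is constant on $C$. By Lemma \ref{contraction}, $E'_{i+1}$ is the pullback of a torsor $E_i$ over $Y_i$.

It remains to check $(*)$ for $E_i$. It holds for $E'_{i+1}$ by Remark \ref{elementary-properties}, so it is enough to lift each morphism $\ProjSp^1_\Omega\to Y_i$ as in $(*)$ to $Y_{i+1}$. If the image is not contained in $\Gamma$, a lift exists by the valuative criterion of properness. Otherwise the morphism factors through $\spec\Omega$, since $\Gamma$ is affine, and again a lift exists.
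\end{proof}

Now take an unramified $G$-torsor over $K$. It spreads out to a dense open subset of $X$, and then by Lemma \ref{codim-two} to a torsor $E$ over an open set $U$ as above. Apply Lemma \ref{chain}. Neither blow-ups nor elementary modifications change the generic fiber. Hence $E_0$ is a $G$-torsor over $R$ that extends the given one. \qed

\section{Proof of Theorem \ref{nis-three}}

We need to know that, for a totally isotropic group, elementary modifications have no effect over affine schemes. This rests on a theorem of Petrov and Stavrova \cite[Theorem 1]{PS09}. Let $H$ be a reductive group over a ring $A$, and let $P$ be a strictly proper parabolic subgroup. Let $E_P(A)$ be the group generated by the $A$-points of the unipotent radicals of $P$ and of an opposite parabolic subgroup. The theorem says that $E_P(A)$ does not depend on $P$, provided that at every maximal ideal of $A$ all irreducible components of the relative root system have rank at least two.

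\begin{lemma}\label{approximation}
Let $H$ be a totally isotropic simply connected semisimple group over a local ring $\Lambda$. Let $B\to B'$ be an {\'e}tale homomorphism of $\Lambda$-algebras, and let $f\in B$ be a nonzerodivisor with $B/fB\cong B'/fB'$. Suppose that a splitting of $H_{B'}$ is given. Then every product of root elements in $H(B'_f)$ belongs both to $H(B_f)H(B')$ and to $H(B')H(B_f)$.
\end{lemma}
\begin{proof}
Give $B'_f$ the ring topology in which the sets $f^jB'$ form a basis of neighborhoods of zero. Then $H(B')$ is an open subgroup of the topological group $H(B'_f)$. Let $\Delta$ be the closure of the image of $H(B_f)$. It is a subgroup contained in both products, so it suffices to show that $\Delta$ contains all root elements. Since $B/f^jB\cong B'/f^jB'$ for all $j$, the image of $B_f$ is dense in $B'_f$. Hence $\Delta$ contains the image of $\AffSp^N(B'_f)$ under any $\Lambda$-morphism $\AffSp^N_\Lambda\to H$.

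Write $H=H_1\times H_2$, where the simple factors of the geometric fibers of $H_1$ have type $A_1$, and those of $H_2$ have rank at least two. It is enough to treat the two groups separately.

Let $P$ be a strictly proper parabolic subgroup of $H_2$ over $\Lambda$. The unipotent radicals of $P$ and of an opposite subgroup are affine spaces as $\Lambda$-schemes. So $E_P(B'_f)\subset\Delta$. Since $H_2$ is split over $B'_f$, the theorem of Petrov and Stavrova applies. It shows that $E_P(B'_f)$ is the group generated by the root elements of $H_2$.

Since $H_1$ is totally isotropic, it is the Weil restriction of $\SL_2$ from a finite {\'e}tale $\Lambda$-algebra $\Lambda_1$. Put $A=B'_f\otimes_\Lambda\Lambda_1$, and let $\omega$ be the determinant form on $A^2$. A root element of $H_1(B'_f)=\SL_2(A)$ lies in the unipotent radical of the stabilizer of a line subbundle $L\subset A^2$. This radical is identified with $L^{\otimes2}$, which is generated by the squares of any set of generators of $L$. So the root element is a product of transvections
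\[
w\mapsto w+a\,\omega(v,w)\,v,\qquad a\in A,\quad v\in L.
\]
For arbitrary $(a,v)$, this formula defines a morphism $\AffSp^3_{\Lambda_1}\to\SL_2$. Its Weil restriction is a morphism from an affine space over $\Lambda$ to $H_1$. Hence these transvections lie in $\Delta$.
\end{proof}

Let $R$, $r$ and $G$ be as in Theorem \ref{nis-three}, and let $E$ be a generically trivial $G$-torsor over $R[1/r]$. By the assumption on $G$, it suffices to extend $E$ to $R$. Lemma \ref{codim-two} does this if $\dim R\leqslant2$. So assume that $\dim R=3$, and extend $E$ to the punctured spectrum $U$.

In Construction \ref{tower}, take $a_\fm=r$. Then every tower is an isomorphism over $\spec R[1/r]$. Apply Lemma \ref{chain}. The torsor $E_0$ over $R$ is generically trivial, and hence trivial.

Let $\widehat R$ be the $r$-adic completion of $R$, and put $B=\widehat R[1/r]$. The scheme of parabolic subgroups is smooth, so a strictly proper parabolic subgroup lifts from $R/rR$ to $\widehat R$. Thus $G^\simc$ is totally isotropic over $\widehat R$. We show by induction on $i$ that $E_i$ is trivial over $B$.

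Assume this for $E_i$. By Remark \ref{elementary-properties}, $E_{i+1}$ is an elementary modification of the pullback of $E_i$, along some divisor $D\subset Y_{i+1}$ with neighborhood $W$. Since $R$ is factorial, the restriction of $D$ to $\spec R[1/r]$ is cut out by an element $f\in R$. The morphism $\spec B\to Y_{i+1}$ is flat and affine. Write $W\times_{Y_{i+1}}\spec B=\spec B'$. A trivialization of $E_i$ over $B$ identifies $\Aut(E_i)^\simc$ with $G^\simc$ there. So over $B$, the torsor $E_{i+1}$ is glued from the trivial torsors over $B_f$ and $B'$ along a product of root elements for some splitting of $G^\simc_{B'}$. By Lemma \ref{approximation}, it is trivial.

For $i=m$, we conclude that $E$ is trivial over $\widehat R[1/r]$. Formal gluing \cite{MB96} of $E|_{R[1/r]}$ with the trivial torsor over $\widehat R$ now extends it to $R$. \qed

\end{document}
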